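\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newcommand{\KK}{\mathsf{KK}}
\newcommand{\Boot}{\mathsf{Boot}}
\newcommand{\unit}{\mathbf 1}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Sec}{\mathcal S}
\newcommand{\Cstar}{\mathrm C^*}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
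\newtheorem*{conv*}{Conventions}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}
\title[The $K$-theory of tensor powers]{The $K$-theory of tensor powers and the geometry of the Kasparov category}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which sequences of groups occur as the $K$-theory of the minimal tensor powers $A, A^{\otimes 2}, A^{\otimes 3},\dots$ of a separable $\Cstar$-algebra: every sequence of countable $\Z/2$-graded abelian groups does. The same holds for the monomials in countably many algebras, so that $K_*(A)$, $K_*(B)$ and $K_*(A\otimes B)$ can be prescribed independently. On the way we show that every separable $\Cstar$-algebra is $E$-equivalent to one whose tensor square is $KK$-contractible. It follows that in the equivariant Kasparov category of any group, the $K$-theory of an object places no restriction on its Balmer support.
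\end{abstract}

\tableofcontents

\section{Introduction}

Write $\KK$ for Kasparov's category of separable $\Cstar$-algebras, and $\KK^G$ for its equivariant version. With the minimal tensor product these are tensor triangulated categories \cite{MN}, so they have a spectrum and a notion of support in the sense of Balmer \cite{Bal}. Their geometry was first studied by Dell'Ambrogio \cite{D1}, who linked $\Spc(\KK^G)$ to the Baum--Connes conjecture and then computed in the subcategory generated by the unit. There, supports can be read off from $K$-theory, and the tensor product property of supports comes from a K\"unneth formula. Later work has clarified the picture for the bootstrap class $\Boot\subset \KK$ and its equivariant analogues \cite{D2,DMe,DMa}. For finite $G$, the equivariant bootstrap class has been identified with a category of $KU_G$-modules \cite{BD2}, which is stratified by $\Spec R(G)$ \cite{BCHNP}.

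The question behind this article is how much of this survives in the whole category. Schochet's K\"unneth formula \cite{Sch} is known to have exceptions (Remark~\ref{rem:history}). One might still expect some relation between the $K$-theory of a tensor product and that of its factors. Our main result is that there is none.

\begin{thm}\label{thm:main}
For each nonzero finitely supported sequence $m=(m_i)_{i\in\N}$ of natural numbers, let $M_m$ be a countable $\Z/2$-graded abelian group. Then there are separable, unital, simple, purely infinite $\Cstar$-algebras $A_0,A_1,\dots$ such that
\[
K_*\Big(\bigotimes_i A_i^{\otimes m_i}\Big)\cong M_m\qquad\text{for all } m .
\]
In particular, every sequence $(M_n)_{n\ge1}$ of countable $\Z/2$-graded abelian groups is of the form $(K_*(A^{\otimes n}))_{n\geq 1}$, and every triple of such groups is of the form $(K_*(A),K_*(B),K_*(A\otimes B))$.
\end{thm}

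The $K$-groups of a separable algebra are countable, so this describes the range of these invariants completely. For example, there is an algebra with $K_0(A^{\otimes n})=\Z$ for $n$ prime, and with all other $K$-groups of its tensor powers zero. The proof is completed in \S\ref{sec:real}. Its analytic input is the next result, proved in \S\ref{sec:sq}.

\begin{thm}\label{thm:square}
For every separable $\Cstar$-algebra $A$ there are a separable $\Cstar$-algebra $X$ and a projection $e\in X$ such that $X\otimes X\simeq 0$ in $\KK$ and such that $A\to A\otimes X$, $a\mapsto a\otimes e$, is an $E$-equivalence. Thus $A$ is $E$-equivalent to an algebra with $KK$-contractible tensor square.
\end{thm}

Already for $A=\C$ this gives an object with the $K$-theory of a point and with empty support. The general consequence for tensor triangular geometry is as follows (see \S\ref{sec:spec}).

\begin{thm}\label{thm:support}
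Let $G$ be a second countable locally compact group and $\mathcal H$ a countable set of closed subgroups. For any two objects $A,A'\in\KK^G$ there is a morphism $A\to A''$ in $\KK^G$ which induces isomorphisms
\[
K_*(A\rtimes_r H)\cong K_*(A''\rtimes_r H)\qquad (H\in\mathcal H)
\]
and whose target satisfies $\supp(A'')=\supp(A')$ in $\Spc(\KK^G)$.
\end{thm}

So the $K$-theoretic support of \cite[Theorem 1.4]{D1} has no extension to $\KK^G$ that still depends only on equivariant $K$-theory (Corollary~\ref{cor:nosupport}). Moreover, a single algebra with vanishing $K$-theory generates $\KK^G$ as a thick tensor ideal (Corollary~\ref{cor:generator}).

The argument has two parts. In \S\ref{sec:sq} we use property (T) to build an extension that stays exact after tensoring with a given algebra $A$, but whose tensor square contains an isometry with one-dimensional cokernel in a place where exactness would forbid it. Iterating, we obtain algebras $X_0,X_1,\dots$ that behave like $\C$ in any tensor product without repetitions, while a repetition makes the product contractible. In \S\ref{sec:graphs} we spread these algebras over the vertex space of a topological graph. The $k$-th tensor power of the result has the $K$-theory of the space of $k$-cliques. It then remains to design the graphs, which is a problem in topology.

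\begin{remark}[Earlier work]\label{rem:history}
Skandalis \cite{Sk} used property (T) to find the first algebras outside the bootstrap class. The known failures of the K\"unneth formula for the minimal tensor product come from failures of exactness that are visible in $K$-theory; see \cite[Remark 4.3]{CEO}, \cite{Oz}, \cite{U}, and the discussion in \cite{Wi}. From this work we take the use of mapping cones of extensions. Kazhdan projections were used to violate exactness by Wassermann \cite{Wa}, and at the level of $K$-theory by Higson, Lafforgue and Skandalis \cite{HLS}. More recently, Bunke and D\"unzinger \cite{BD1} showed that the bootstrap class is not closed under products, by violating the K\"unneth formula for the maximal tensor product. Farah \cite{F} found a counterexample to the universal coefficient theorem for $K$-homology, and compressed isometries by Kazhdan projections in a way related to Lemma~\ref{lem:shift}. These works exhibit particular failures. To prescribe all the groups we must also ensure that no other failure occurs, and this is the purpose of Lemma~\ref{lem:exact}.
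\end{remark}

\begin{remark}
Everything here rests on the non-exactness of the minimal tensor product. We prove nothing about exact or nuclear algebras, about the maximal tensor product, or about the Baum--Connes conjecture, and we do not compute $\Spc(\KK^G)$.
\end{remark}

\begin{conv*}
We write $\otimes$ for the minimal and $\odot$ for the algebraic tensor product. An algebra is \emph{contractible} if it is zero in $\KK$. Spaces are locally compact, Hausdorff and second countable, and $K^*(\Omega):=K_*(C_0(\Omega))$. The set $\N$ contains $0$.
\end{conv*}

\section{Preliminaries}

\subsection{Limits}\label{subsec:limits}

The homotopy colimit of a sequence $A_1\to A_2\to\cdots$ in $\KK$ is the cone of $1-\mathrm{shift}$ on $\bigoplus_nA_n$. It vanishes if all the morphisms do. Both $K_*$ and $\otimes$ preserve countable coproducts and take triangles to long exact sequences and triangles, respectively. Hence, for $k$ sequences $(A^1_n),\dots,(A^k_n)$,
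\begin{equation}\label{eq:hocolim}
K_*\Big(\bigotimes_{a=1}^k\hocolim_n A^a_n\Big)\cong\colim_n K_*\Big(\bigotimes_{a=1}^k A_n^a\Big).
\end{equation}

Now let $A$ be the closure of an increasing union of $\Cstar$-subalgebras $A_n$. We use two standard facts. If there are completely positive contractions $A\to A_n$ converging pointwise to the identity, then $A\simeq\hocolim A_n$ in $\KK$ \cite[\S2.4]{MN}. If every inclusion $A_n\subset A_{n+1}$ is an $E$-equivalence, then so is $A_1\subset A$, by the Milnor sequence in $E$-theory \cite[Ch.~7]{GHT}.

\begin{defi}
A \emph{pointed algebra} is a separable $\Cstar$-algebra $B$ with a nonzero projection $e\in B$. Given a countable family $(B_i,e_i)_{i\in I}$, put $B_F:=\bigotimes_{i\in F}B_i$ for finite $F\subset I$, with $B_\emptyset=\C$. Tensoring with the missing $e_i$ embeds $B_F$ in $B_{F'}$ for $F\subset F'$. For any $S\subset I$, let $B_S$ be the inductive limit of the $B_F$ over the finite $F\subset S$. It is a pointed subalgebra of $B_I$, and $B_S\otimes B_{S'}\cong B_{S\cup S'}$ if $S$ and $S'$ are disjoint.
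\end{defi}

\subsection{Mapping cones}

Let $q:E\to R$ be a surjection of separable $\Cstar$-algebras with kernel $J$. Its mapping cone is
\[
C_q:=\{(a,f)\in E\oplus C_0([0,1),R)\mid f(0)=q(a)\}.
\]
By excision, the inclusion $J\to C_q$, $a\mapsto(a,0)$, is an $E$-equivalence.

\begin{lemma}\label{lem:cone}
\begin{itemize}
\item[(a)] If $A$ is separable and $\ker(\id_A\otimes q)=A\otimes J$, then $A\otimes J\to A\otimes C_q$ is an $E$-equivalence.
\item[(b)] The inclusion $J\otimes J\to C_q\otimes C_q$ extends to a $*$-homomorphism on the ideal $\mathcal J:=\ker(q\otimes\id_E)\cap\ker(\id_E\otimes q)$ of $E\otimes E$.
\end{itemize}
\end{lemma}

\begin{proof}
For every $A$ we have $A\otimes C_q=C_{\id_A\otimes q}$ inside $(A\otimes E)\oplus C_0([0,1),A\otimes R)$. The inclusion ``$\subset$'' is clear. For the other, note that $\sigma(a)=(a,(1-t)q(a))$ is a completely positive map $E\to C_q$, and that any $(x,f)\in C_{\id_A\otimes q}$ differs from $(\id_A\otimes\sigma)(x)$ by an element of $A\otimes C_0((0,1),R)$. Part (a) is now excision for $\id_A\otimes q$.

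For (b), let $x\in\mathcal J$. Then $(x,0)\in C_{\id_E\otimes q}=E\otimes C_q$, and $q\otimes\id_{C_q}$ sends this element to $((q\otimes\id_E)(x),0)=0$. So $((x,0),0)$ lies in $C_{q\otimes\id_{C_q}}=C_q\otimes C_q$, and this is the required map.
\end{proof}

\subsection{Band operators}

Let $H=\bigoplus_{k\in\Z}H_k$ be a Hilbert space. For $I\subset\Z$ let $1_I$ be the projection onto the summands with $k\in I$. The following estimate is familiar from the theory of limit operators.

\begin{lemma}\label{lem:band}
Let $T\in\mathcal B(H)$ satisfy $1_{\{k\}}T1_{\{l\}}=0$ whenever $|k-l|>r$. Then, for every $\ell\ge1$,
\[
\|T\|\le(1+2r/\ell)^{1/2}\,\sup\{\|T1_I\|\mid I\text{ an interval with }|I|=\ell+2r\}.
\]
\end{lemma}

\begin{proof}
Call the supremum $M$. If $I$ is an interval with $|I|=\ell$ and $I^+$ is its $r$-neighbourhood, then $1_IT=1_IT1_{I^+}$, so $\|1_IT\xi\|^2\le M^2\|1_{I^+}\xi\|^2$. Summing over all such $I$ gives $\ell\|T\xi\|^2\le M^2(\ell+2r)\|\xi\|^2$.
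\end{proof}

\section{Objects of square zero}\label{sec:sq}

Throughout this section $A$ is a fixed separable $\Cstar$-algebra, faithfully represented on a Hilbert space. Most of the work goes into the following statement.

\begin{prop}\label{prop:key}
There is a pointed algebra $(B,e)$ such that $[e\otimes e]=0$ in $K_0(B\otimes B)$ and such that $A\to A\otimes B$, $a\mapsto a\otimes e$, is an $E$-equivalence.
\end{prop}

\subsection{Strings of representations}

Let $\Gamma=\mathrm{SL}_3(\Z)$, and let $p_1<p_2<\cdots$ be the primes. For $k\geq1$ and $\delta\in\{0,1\}$, let $V_k^\delta$ be the representation of $\Gamma$ on the functions with sum zero on the projective plane over $\mathbb F_p$, where $p=p_{2k-1+\delta}$. It has dimension $p^2+p$, and it is irreducible because the action on the plane is doubly transitive. These representations are nontrivial and pairwise inequivalent. Let $V_0^0=V_0^1=\C$ be the trivial representation.

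Each $V_k^\delta$ is defined over $\mathbb R$, and we fix a real orthonormal basis $b_1,b_2,\dots$ in each. By Bertrand's postulate,
\begin{equation}\label{eq:dims}
\dim V_k^\delta<\dim V_{k+1}^{\delta'}\le 64\dim V_k^\delta\qquad\text{for all }k,\delta,\delta'.
\end{equation}

Let $\mathcal F$ be the free unital $*$-algebra on symbols $s$, $\chi$ and $u_g$ $(g\in\Gamma)$.

\begin{defi}
A \emph{string} is a function $c:I\to\{0,1\}$ on a finite or infinite interval $I\subset\N$. It determines two representations $\rho_c^+$ and $\rho_c^-$ of $\mathcal F$ on
\[
H_c:=\bigoplus_{k\in I}V_k^{c(k)}.
\]
In both, $u_g$ acts as $g$, and $s$ sends the vector $b_i$ of the $k$-th summand to the vector $b_i$ of the $(k+1)$-st summand, or to zero if $k=\max I$. Finally, $\rho_c^+(\chi)=1$ and $\rho_c^-(\chi)=0$.
\end{defi}

For $w\in A\odot\mathcal F$ and a representation $\rho$ of $\mathcal F$ we abbreviate $(\id_A\odot\rho)(w)$ to $\rho(w)$. For $n\ge1$ define the finite numbers
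\[
\nu^\pm(w,n):=\lim_{m\to\infty}\ \sup\big\{\|\rho_c^\pm(w)\|\ \big|\ c:I\to\{0,1\},\ |I|=n,\ \min I\ge m\big\}.
\]

\begin{construction}\label{con:E}
Let $\mathcal W\subset A\odot\mathcal F$ be the countable set of finite sums of elements $a\otimes(\text{word})$, with $a$ in a fixed countable dense subset of $A$. Let $(w_j,n_j,\sigma_j)_{j\ge1}$ be a sequence in which every element of $\mathcal W\times\{1,2,\dots\}\times\{+,-\}$ occurs infinitely often. Choose inductively strings $c_j$ on pairwise disjoint intervals $I_j\subset\N\smallsetminus\{0\}$ with $|I_j|=n_j$ and
\[
\|\rho^{\sigma_j}_{c_j}(w_j)\|\ge\nu^{\sigma_j}(w_j,n_j)-1/j .
\]
Define an infinite string $c:\N\to\{0,1\}$ by $c=1-c_j$ on $I_j$ and $c=0$ elsewhere. Put
\[
\pi_0:=\rho_c^+\oplus\rho_c^-,\qquad \pi_1:=\bigoplus_j\rho_{c_j}^{\sigma_j},\qquad\pi:=\pi_0\oplus\pi_1,
\]
acting on $H_0=H_c\oplus H_c$, on $H_1$, and on $H=H_0\oplus H_1$. Let $J$ be the algebra of compact operators on $H_0$, acting by zero on $H_1$. Let $E\subset\mathcal B(H)$ be the closure of $\pi(\mathcal F)+J$. It is a separable $\Cstar$-algebra containing $J$ as an ideal. Write $q:E\to R:=E/J$ for the quotient map.
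\end{construction}

The summand $\pi_1$ is designed to have two properties. First, $A$ cannot tell it apart from the far end of $\pi_0$:
\begin{equation}\label{eq:dominate}
\nu^\pm(w,n)\le\|\pi_1(w)\|\qquad\text{for all }w\in\mathcal W\text{ and }n\geq 1.
\end{equation}
Second, $\Gamma$ can: each irreducible representation of $\Gamma$ that occurs in $H_1$ occurs only once in $H$. This is because the $I_j$ are disjoint and $c\ne c_j$ at every point of $I_j$.

\subsection{Exactness relative to $A$}

\begin{lemma}\label{lem:exact}
The kernel of $\id_A\otimes q:A\otimes E\to A\otimes R$ is $A\otimes J$.
\end{lemma}

\begin{proof}
Restriction to $H_1$ is a representation of $R$, so $\|\pi_1(w)\|\le\|(\id_A\otimes q)(\pi(w))\|$. The image of $\pi(\mathcal W)$ in $(A\otimes E)/(A\otimes J)$ is dense. Therefore the map from this quotient to $A\otimes R$ is isometric once we show that
\begin{equation}\label{eq:dist}
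\operatorname{dist}(\pi(w),A\otimes J)\le\|\pi_1(w)\|\qquad(w\in\mathcal W).
\end{equation}

Grade $H_0$ by the index $k\in\N$. The projection $1_{[0,m]}$ has finite rank, so $\pi(w)1_{[0,m]}\in A\otimes J$. Hence the distance in \eqref{eq:dist} is at most the larger of $\|\pi_1(w)\|$ and $\|\pi_0(w)1_{(m,\infty)}\|$, for every $m$.

Let $r$ bound the lengths of the words in $w$. Fix $\ell\ge1$, put $n=\ell+4r$, and let $m\ge r$. Suppose that $I\subset(m,\infty)$ is an interval with $|I|\le\ell+2r$. Its $r$-neighbourhood lies in an interval $I'$ with $|I'|=n$ and $\min I'>m-r$. A word of length at most $r$, applied to a vector supported in $I$, involves only the summands in $I'$. Thus
\[
\|\pi_0(w)1_I\|\le\max_\pm\|\rho^\pm_{c|_{I'}}(w)\|.
\]
Applying Lemma~\ref{lem:band} to $\pi_0(w)1_{(m,\infty)}$, and then \eqref{eq:dominate}, we obtain
\[
\limsup_{m\to\infty}\|\pi_0(w)1_{(m,\infty)}\|\le(1+2r/\ell)^{1/2}\max_\pm\nu^\pm(w,n)\le(1+2r/\ell)^{1/2}\|\pi_1(w)\|.
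\]
Letting $\ell\to\infty$ proves \eqref{eq:dist}.
\end{proof}

\subsection{An isometry in the tensor square}

Let $e_+,e_-\in J$ be the rank one projections onto the summand $k=0$ in the first and the second copy of $H_c$. Recall the ideal $\mathcal J\subset E\otimes E$ of Lemma~\ref{lem:cone}; it contains $J\otimes J$.

\begin{lemma}\label{lem:shift}
We have $[e_+\otimes e_+]=0$ in $K_0(\mathcal J)$.
\end{lemma}

\begin{proof}
The group $\Gamma$ has property (T) \cite{BHV}. Therefore $\Cstar(\Gamma)$ contains a projection which acts in every unitary representation as the projection onto the invariant vectors \cite{AW}. Let $\kappa\in E\otimes E\subset\mathcal B(H\otimes H)$ be its image under $g\mapsto\pi(u_g)\otimes\pi(u_g)$. Since $\pi(\chi)$ is a projection commuting with $\Gamma$,
\[
P:=\kappa\cdot\big(\pi(\chi)\otimes(1-\pi(\chi))\big)
\]
is a projection in $E\otimes E$.

We determine its range. For real irreducible representations $V$ and $V'$, the invariant subspace of $V\otimes V'$ is one-dimensional if $V\cong V'$ and zero otherwise. The only irreducible representations that occur both in the range and in the kernel of $\pi(\chi)$ are the $V_k^{c(k)}$, and each occurs once on either side. So, with $d_k=\dim V_k^{c(k)}$, the range of $P$ has the orthonormal basis
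\[
\omega_k=d_k^{-1/2}\sum_{i=1}^{d_k}b_i\otimes b_i\in V_k^{c(k)}\otimes V_k^{c(k)}\qquad(k\in\N),
\]
where the two tensor factors are taken in the first and the second copy of $H_c$.

Next, $P\in\mathcal J$. Let $\varphi=\langle\,\cdot\,\xi,\eta\rangle$, where $\xi$ and $\eta$ lie in finitely many of the irreducible summands of $H$. Only finitely many $\omega_k$ contribute to the slice $(\id\otimes\varphi)(P)$, which is therefore a finite rank operator on $H_0$. So $(\id\otimes\varphi)((q\otimes\id)(P))=0$. Such functionals separate the points of $E$, and hence their slice maps separate the points of $R\otimes E$. Thus $(q\otimes\id)(P)=0$. In the same way $(\id\otimes q)(P)=0$.

Now put $T:=P(\pi(s)\otimes\pi(s))P\in P\mathcal JP$. From the formula for $\omega_k$,
\[
T\omega_k=(d_k/d_{k+1})^{1/2}\,\omega_{k+1}.
\]
By \eqref{eq:dims}, $T^*T\ge P/64$. So we may form $U:=T(T^*T)^{-1/2}$ in $P\mathcal JP$, and $U\omega_k=\omega_{k+1}$. The projection onto $\C\omega_0$ is $e_+\otimes e_-$, so
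\[
U^*U=P,\qquad UU^*=P-e_+\otimes e_- .
\]
Hence $[e_+\otimes e_-]=0$ in $K_0(\mathcal J)$. Finally, $e_+\otimes e_-$ is equivalent to $e_+\otimes e_+$ in $J\otimes J$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Take $B=C_q$ and $e=(e_+,0)$. The map $a\mapsto a\otimes e$ is the corner embedding $A\to A\otimes J$ followed by $A\otimes J\to A\otimes C_q$. It is an $E$-equivalence by Lemma~\ref{lem:exact} and Lemma~\ref{lem:cone}(a). The class $[e\otimes e]$ vanishes by Lemma~\ref{lem:shift} and Lemma~\ref{lem:cone}(b).
\end{proof}

\subsection{An independent family}

The next theorem contains Theorem~\ref{thm:square}.

\begin{thm}\label{thm:family}
There are pointed algebras $(X_t,e_t)_{t\in\N}$ such that:
\begin{itemize}
\item[(a)] $X_t\otimes X_t$ is contractible for every $t$.
\item[(b)] $A\to A\otimes X_F$ is an $E$-equivalence for every finite $F\subset\N$.
\end{itemize}
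\end{thm}

\begin{proof}
Choose pointed algebras $B_0,B_1,\dots$ inductively, obtaining $B_n$ from Proposition~\ref{prop:key} applied to the algebra $\bigoplus_{F\subset\{0,\dots,n-1\}}A\otimes B_F$. Then $A\otimes B_F\to A\otimes B_{F\cup\{n\}}$ is an $E$-equivalence whenever all elements of $F$ are less than $n$. By \S\ref{subsec:limits}, $A\to A\otimes B_S$ is an $E$-equivalence for every subset $S\subset\N$. Partition $\N$ into infinite sets $S_0,S_1,\dots$ and put $X_t:=B_{S_t}$. This gives (b).

For (a), let $F_n$ consist of the first $n$ elements of $S_t$. The algebra $X_t\otimes X_t$ is the closure of the increasing union of the $B_{F_n}\otimes B_{F_n}$. On each $B_i$ choose a state which takes the value $1$ on the distinguished projection. Slicing by these states gives completely positive contractive retractions onto the $B_{F_n}\otimes B_{F_n}$. So $X_t\otimes X_t$ is the homotopy colimit of these algebras. Each connecting map is the exterior product with a class $[e\otimes e]=0$, and is therefore zero in $\KK$.
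\end{proof}

\section{Tensor powers and cliques}\label{sec:graphs}

In this section and the next we fix a family $(X_t)$ as in Theorem~\ref{thm:family}, for $A=\C$. For finite sets $F_1,\dots,F_k\subset\N$ we then have the following alternative:
\begin{equation}\label{eq:alternative}
\parbox{0.82\textwidth}{if the $F_a$ are pairwise disjoint, then $\C\to X_{F_1}\otimes\cdots\otimes X_{F_k}$ is an isomorphism on $K$-theory; otherwise $X_{F_1}\otimes\cdots\otimes X_{F_k}$ is contractible.}
\end{equation}

\subsection{Algebras of sections}

Let $(B_i)_{i\in I}$ be a countable family of pointed algebras, and $(O_i)_{i\in I}$ a family of open subsets of a space $\Omega$. For $\omega\in\Omega$ put $I(\omega)=\{i\mid\omega\in O_i\}$. Define
\[
\Sec(\Omega):=\{f\in C_0(\Omega,B_I)\mid f(\omega)\in B_{I(\omega)}\text{ for all }\omega\}.
\]
This is a separable $\Cstar$-algebra containing $C_0(\Omega)=C_0(\Omega,B_\emptyset)$. For a locally closed subset $\Omega'\subset\Omega$, define $\Sec(\Omega')$ using the sets $O_i\cap\Omega'$. For finite $F\subset I$ write $O_F=\bigcap_{i\in F}O_i$, with $O_\emptyset=\Omega$.

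\begin{lemma}\label{lem:sections}
The algebra $\Sec(\Omega)$ is the closed linear span of the subalgebras $C_0(O_F)\otimes B_F$, for $F\subset I$ finite. If $\Omega'\subset\Omega$ is closed, restriction gives an exact sequence
\[
0\to\Sec(\Omega\smallsetminus\Omega')\to\Sec(\Omega)\to\Sec(\Omega')\to0 .
\]
\end{lemma}

\begin{proof}
These subalgebras lie in $\Sec(\Omega)$. Conversely, let $f\in\Sec(\Omega)$ and $\varepsilon>0$. Each $\omega$ has a neighbourhood, contained in $O_F$ for some finite $F\subset I(\omega)$, on which $f$ is within $\varepsilon$ of a constant in $B_F$. A partition of unity over the compact set $\{\|f\|\ge\varepsilon\}$ proves the first claim. Restriction is then surjective, because each $C_0(O_F)\to C_0(O_F\cap\Omega')$ is. Its kernel is as stated by definition.
\end{proof}

\subsection{The algebra of a marked graph}

\begin{defi}
A \emph{graph} is a space $\Delta$ with a closed, symmetric, irreflexive relation, called adjacency. Its space of \emph{$k$-cliques} is the closed subset $\Cl_k(\Delta)\subset\Delta^k$ of tuples with pairwise adjacent entries; in particular $\Cl_1(\Delta)=\Delta$. A subset of $\Delta$ is \emph{independent} if no two of its points are adjacent.

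A \emph{marking} is a family $(O_t)_{t\in T}$ of independent open sets, with $T\subset\N$, such that any two non-adjacent points (distinct or not) lie in a common $O_t$. The algebra of the marked graph is $W:=\Sec(\Delta)$, formed with the $X_t$ and the $O_t$.
\end{defi}

\begin{remark}\label{rem:marking}
If $x$ and $y$ are not adjacent, then none of $(x,x)$, $(x,y)$, $(y,x)$, $(y,y)$ is in the closed adjacency relation. So $\{x,y\}$ has an independent open neighbourhood. By second countability, any countable family of independent open sets can be completed to a marking by adding countably many sets.
\end{remark}

Consider on $\Delta^k$ the open sets $O_{(t,a)}=\{x\mid x_a\in O_t\}$, for $(t,a)\in T\times\{1,\dots,k\}$, with the pointed algebras $B_{(t,a)}=X_t$. Then
\[
W^{\otimes k}=\Sec(\Delta^k).
\]
Indeed, by Lemma~\ref{lem:sections} both sides are the closed span in $C_0(\Delta^k)\otimes X_T^{\otimes k}$ of the algebras $C_0(O_{F_1}\times\cdots\times O_{F_k})\otimes X_{F_1}\otimes\cdots\otimes X_{F_k}$.

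\begin{thm}\label{thm:clique}
For every $k\ge1$, the restriction map and the inclusion
\[
W^{\otimes k}\longrightarrow\Sec(\Cl_k(\Delta))\longleftarrow C_0(\Cl_k(\Delta))
\]
are isomorphisms on $K$-theory.
\end{thm}

\begin{proof}
For a locally closed $\Omega\subset\Delta^k$, let $\Sec_n(\Omega)\subset\Sec(\Omega)$ be the algebra defined using only the indices $t\le n$. For $x\in\Omega$ let $F_a(x)=\{t\le n\mid x_a\in O_t\}$. The sets $\{x\mid\sum_a|F_a(x)|\ge j\}$ form a finite filtration of $\Omega$ by open subsets. Each difference of consecutive terms is a finite disjoint union of relatively open pieces $\Sigma$ on which all the $F_a$ are constant. By Lemma~\ref{lem:sections}, $\Sec_n(\Omega)$ is therefore an iterated extension of the algebras
\begin{equation}\label{eq:stratum}
C_0(\Sigma)\otimes X_{F_1}\otimes\cdots\otimes X_{F_k},
\end{equation}
compatibly with the description of $C_0(\Omega)$ as an iterated extension of the $C_0(\Sigma)$.

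Take first $\Omega=\Cl_k(\Delta)$. Since each $O_t$ is independent, the $F_a$ are pairwise disjoint on every piece. By \eqref{eq:alternative} and the K\"unneth formula for the commutative algebra $C_0(\Sigma)$, the inclusion of $C_0(\Sigma)$ in \eqref{eq:stratum} is an isomorphism on $K$-theory. By the five lemma, so is $C_0(\Omega)\to\Sec_n(\Omega)$. The union of the $\Sec_n(\Omega)$ is dense in $\Sec(\Omega)$, so the claim about the inclusion follows from the continuity of $K$-theory.

Next let $\Omega_n\subset\Delta^k$ be the open set of those $x$ for which two of the sets $F_a(x)$ meet. On $\Omega_n$ every algebra \eqref{eq:stratum} is contractible, so $K_*(\Sec_n(\Omega_n))=0$. By the definition of a marking, the $\Omega_n$ increase to $\Delta^k\smallsetminus\Cl_k(\Delta)$. By Lemma~\ref{lem:sections}, the algebras $\Sec_n(\Omega_n)$ then increase to a dense subalgebra of $\Sec(\Delta^k\smallsetminus\Cl_k(\Delta))$. This is the kernel of the restriction map, and its $K$-theory vanishes.
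\end{proof}

\begin{remark}\label{rem:colours}
Suppose that $\Delta=\bigsqcup_i\Delta^i$ is partitioned into open subsets. Then $W=\bigoplus_iW^i$, and the maps of Theorem~\ref{thm:clique} are direct sums. They identify the $K$-theory of $W^{i_1}\otimes\cdots\otimes W^{i_k}$ with that of $\Cl_k(\Delta)\cap(\Delta^{i_1}\times\cdots\times\Delta^{i_k})$.
\end{remark}

\section{The realization theorem}\label{sec:real}

Let groups $M_m$ be given as in Theorem~\ref{thm:main}. Choose spaces $Y_m$ with $K^*(Y_m)\cong M_m$; these exist by \cite[Cor.~23.10.3]{Bl}. Let $\D$ be the open unit disc, and let $\Conf_k(\Omega)\subset\Omega^k$ be the space of tuples of distinct points of $\Omega$.

\subsection{Configuration graphs}

Fix $N\ge1$. A \emph{configuration} is a nonempty finite subset $S$ of the closed polydisc $\overline\D{}^N$, together with a colouring $S\to\N$. Its \emph{type} $m(S)$ is the sequence counting the points of each colour.

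\begin{construction}\label{con:graph}
A point of $\Delta_N$ is a quadruple $(S,v,y,\tau)$ consisting of
\begin{itemize}
\item a configuration $S$ and a point $v\in S$ lying in the open polydisc $\D^N$,
\item a point $y\in Y_{m(S)}$,
\item a function $\tau:S\smallsetminus\{v\}\to[0,\infty)$.
\end{itemize}
The quadruples with a given type $m$ and a given colour of $v$ form an open and closed subset. With $n=\sum_i m_i$, it is topologized as the quotient of
\[
\{(v_1,\dots,v_n)\in\Conf_n(\overline\D{}^N)\mid v_1\in\D^N\}\times Y_m\times[0,\infty)^{n-1}
\]
by the finite group of colour-preserving renumberings of $v_2,\dots,v_n$. We declare $(S,v,y,\tau)$ and $(S',v',y',\tau')$ adjacent if
\[
S=S',\qquad y=y',\qquad v\ne v',\qquad\tau(v')=\tau'(v)=0 .
\]
This relation is symmetric and irreflexive. It is closed, because distinct points of a configuration stay distinct in a convergent sequence of configurations. So $\Delta_N$ is a graph. Let $\Delta_N^i\subset\Delta_N$ be the part where $v$ has colour $i$.
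\end{construction}

Fix colours $i_1,\dots,i_k$, and let $m$ be the sequence counting how often each colour occurs among them. Put
\[
\Lambda_N:=\Cl_k(\Delta_N)\cap(\Delta_N^{i_1}\times\cdots\times\Delta_N^{i_k}).
\]
All members of a clique share the same $S$ and $y$.

\begin{lemma}\label{lem:cliques}
The open and closed part of $\Lambda_N$ where $|S|=k$ is $\Conf_k(\D^N)\times Y_m$. Its complement has vanishing $K$-theory.
\end{lemma}

\begin{proof}
A point of $\Lambda_N$ consists of $S$, $y$, distinct points $v_1,\dots,v_k\in S\cap\D^N$ of colours $i_1,\dots,i_k$, and the numbers
\[
\tau_a(v)\in[0,\infty),\qquad 1\le a\le k,\quad v\in S\smallsetminus\{v_1,\dots,v_k\}.
\]
These numbers are unconstrained, and the remaining values of the $\tau_a$ are zero. If $|S|=k$, then $S$ is determined by $(v_1,\dots,v_k)$ and has type $m$, and there are no such numbers. If $|S|>k$, there is at least one. Recording their minimum and subtracting it from all of them identifies this part of $\Lambda_N$ with a product $\Omega\times[0,\infty)$. Its algebra of functions is a cone.
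\end{proof}

\subsection{Stabilization}

It remains to remove the contribution of $\Conf_k(\D^N)$, which we do by letting $N$ grow. Let $\mathrm{pr}:\overline\D{}^{N+1}\to\overline\D{}^N$ forget the last coordinate. Let $O\subset\Delta_{N+1}$ be the open set where $\mathrm{pr}$ is injective on $S$. Define
\[
\phi=(\phi',\phi''):O\longrightarrow\Delta_N\times\D ,
\]
where $\phi'$ applies $\mathrm{pr}$ to $S$ and $v$ and keeps the colours, $y$ and $\tau$, and $\phi''$ is the last coordinate of $v$. The data forgotten by $\phi$ are the last coordinates of the other points of $S$. So $\phi$ is a bundle with compact fibres $\overline\D{}^{|S|-1}$, and in particular it is proper. The map $\phi'$ preserves types, colours and adjacency.

Choose sets $T_1\subset T_2\subset\cdots\subset\N$ such that $T_1$ and all $T_{N+1}\smallsetminus T_N$ are infinite. We define markings $(O_t^N)_{t\in T_N}$ of the $\Delta_N$ inductively, starting from any marking of $\Delta_1$. For $t\in T_N$ put $O_t^{N+1}:=(\phi')^{-1}(O_t^N)$. These sets are open, and they are independent because $\phi'$ preserves adjacency. Complete them to a marking using the new indices (Remark~\ref{rem:marking}).

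Let $W_N=\bigoplus_iW_N^i$ be the algebra of the marked graph $\Delta_N$. We regard all sections as taking values in $X_\N$. If $\phi'(x)\in O_t^N$, then $x\in O_t^{N+1}$. So pulling back along the proper map $\phi$ and extending by zero defines $*$-homomorphisms
\[
\psi_N^i:W_N^i\otimes C_0(\D)\longrightarrow W_{N+1}^i .
\]
Composing with the Bott isomorphism gives morphisms $W_N^i\to W_{N+1}^i$ in $\KK$.

\begin{lemma}\label{lem:colimit}
We have $\colim_NK_*(W_N^{i_1}\otimes\cdots\otimes W_N^{i_k})\cong M_m$.
\end{lemma}

\begin{proof}
Write $C_N=\Conf_k(\D^N)$ and $Y=Y_m$. By Theorem~\ref{thm:clique}, Remark~\ref{rem:colours} and Lemma~\ref{lem:cliques}, the $N$-th group is $K^*(C_N\times Y)$. We first identify the connecting maps.

Since $\phi'$ preserves adjacency, $\phi^k$ restricts to a proper map $\Lambda_{N+1}\cap O^k\to\Lambda_N\times\D^k$. Pulling back along it and extending by zero gives the second and third vertical maps in the commutative diagram
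\[
\begin{array}{ccccc}
\bigotimes_a\big(W_N^{i_a}\otimes C_0(\D)\big)&\longrightarrow&\Sec(\Lambda_N)\otimes C_0(\D^k)&\longleftarrow&C_0(\Lambda_N\times\D^k)\\[2pt]
\big\downarrow&&\big\downarrow&&\big\downarrow\\[2pt]
\bigotimes_aW_{N+1}^{i_a}&\longrightarrow&\Sec(\Lambda_{N+1})&\longleftarrow&C_0(\Lambda_{N+1}).
\end{array}
\]
The first vertical map is $\bigotimes_a\psi_N^{i_a}$, and the horizontal maps are isomorphisms on $K$-theory. The third vertical map preserves the decomposition according to $|S|$. Where $|S|=k$, it is extension by zero along the open inclusion
\[
C_N\times\D^k\times Y\subset C_{N+1}\times Y .
\]
So the connecting map is the Bott isomorphism followed by this extension by zero.

Let $U\subset\D^k$ be a product of $k$ pairwise disjoint open discs. The inclusion $C_0(U)\subset C_0(\D^k)$ is a $KK$-equivalence, so we may replace $\D^k$ by $U$ in this description. A tuple with distinct last coordinates consists of distinct points, so
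\[
C_N\times U\ \subset\ \D^{Nk}\times U\ \subset\ C_{N+1}.
\]
Hence the connecting map factors as
\[
K^*(C_N\times Y)\xrightarrow{\ \alpha_N\ }K^*(\D^{Nk}\times Y)\xrightarrow{\ \beta_N\ }K^*(C_{N+1}\times Y).
\]
Here $\alpha_N$ is extension by zero, and $\beta_N$ is the Bott isomorphism for $U$ followed by extension by zero. The composite $\alpha_{N+1}\beta_N$ is the Bott isomorphism followed by extension by zero along $\D^{Nk}\times U\subset\D^{(N+1)k}$, so it is invertible. The colimit is therefore $K^*(\D^{k}\times Y)\cong M_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $A_i:=\hocolim_NW_N^i$ in $\KK$. This does not depend on the colours $i_1,\dots,i_k$ fixed above. By \eqref{eq:hocolim} and Lemma~\ref{lem:colimit}, $K_*(A_{i_1}\otimes\cdots\otimes A_{i_k})\cong M_m$ for every choice of these colours.

Finally, every separable $\Cstar$-algebra is $KK$-equivalent to a separable, unital, simple, purely infinite one \cite[Prop.~4.1 and 4.2]{BKP}. Replacing the $A_i$ by such models does not change their tensor products in $\KK$.
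\end{proof}

\section{Consequences for the spectrum}\label{sec:spec}

Let $G$ be a second countable locally compact group. Recall from \cite{Bal} that $\supp(A)\subset\Spc(\KK^G)$ is the set of prime tensor ideals not containing $A$. Supports take direct sums to unions and tensor products to intersections, and the support of each term of an exact triangle lies in the union of the supports of the other two.

Equipping an algebra with the trivial action is a tensor triangulated functor $\KK\to\KK^G$. For $X$ with the trivial action and $H\le G$ closed, there is a natural isomorphism
\begin{equation}\label{eq:crossed}
(A\otimes X)\rtimes_rH\cong(A\rtimes_rH)\otimes X .
\end{equation}
Given $(X,e)$ as in Theorem~\ref{thm:square}, complete $[e]$ to an exact triangle
\begin{equation}\label{eq:triangle}
\unit\xrightarrow{\ [e]\ }X\longrightarrow L\longrightarrow T\unit ,
\end{equation}
where $T$ now denotes the translation functor. Since $X\otimes X\simeq0$, we have $\supp(X)=\emptyset$, and hence $\supp(L)=\Spc(\KK^G)$.

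\begin{proof}[Proof of Theorem \ref{thm:support}]
Apply Theorem~\ref{thm:square} to the separable algebra $\bigoplus_{H\in\mathcal H}(A\oplus A')\rtimes_rH$, and form \eqref{eq:triangle}. Put
\[
A'':=(A\otimes X)\oplus(A'\otimes L),
\]
and let $A\to A''$ be $\id_A\otimes[e]$ followed by the inclusion of the first summand. By \eqref{eq:crossed}, both $A\to A\otimes X$ and $A'\to A'\otimes X$ induce isomorphisms on $K_*(-\rtimes_rH)$ for $H\in\mathcal H$. The second statement means that $K_*((A'\otimes L)\rtimes_rH)=0$. So $A\to A''$ induces the required isomorphisms. Finally, $\supp(A'')=\emptyset\cup\supp(A')$.
\end{proof}

For the last two statements we take $(X,e)$ from Theorem~\ref{thm:square} with $A=\C$.

\begin{cor}\label{cor:generator}
The algebra $L$ is zero in $E$-theory, so $K_*(L)=0$. Nevertheless, $\unit$ lies in the thick subcategory of $\KK$ generated by $L$ and $L\otimes L$. In particular, $L$ generates $\KK^G$ as a thick tensor ideal, for every $G$.
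\end{cor}

\begin{proof}
The first claim holds because $[e]$ is an $E$-equivalence. Tensoring \eqref{eq:triangle} with $X$ shows that $X\otimes L\simeq TX$. Tensoring it with $L$ then gives an exact triangle $L\to TX\to L\otimes L\to TL$. So $X$, and hence $\unit$, lies in the thick subcategory generated by $L$ and $L\otimes L$.
\end{proof}

\begin{cor}\label{cor:nosupport}
Let $G$ be compact. Let $\sigma$ assign to each object of $\KK^G$ a subset of some fixed set, with $\sigma(0)=\emptyset$ and $\sigma(A\otimes B)=\sigma(A)\cap\sigma(B)$. Suppose that $\sigma(A)=\sigma(B)$ whenever some morphism $A\to B$ is an isomorphism on $K^H_*$ for all closed subgroups $H\le G$. Then $\sigma(A)=\emptyset$ for all $A$.
\end{cor}

\begin{proof}
For compact $H$, the algebra $\Cstar(H)$ is a direct sum of matrix algebras. So $[e]:\unit\to X$ is an isomorphism on $K_*^H\cong K_*(-\rtimes H)$, by \eqref{eq:crossed}. Hence
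\[
\sigma(\unit)=\sigma(X)=\sigma(X\otimes X)=\emptyset,
\]
and $\sigma(A)=\sigma(A)\cap\sigma(\unit)=\emptyset$ for every $A$.
\end{proof}

\begin{thebibliography}{BCHNP}

\bibitem[AW]{AW} C.~A. Akemann and M.~E. Walter, \emph{Unbounded negative definite functions}, Canad. J. Math. 33 (1981).

\bibitem[Bal]{Bal} P. Balmer, \emph{The spectrum of prime ideals in tensor triangulated categories}, J. Reine Angew. Math. 588 (2005).

\bibitem[BCHNP]{BCHNP} T. Barthel, N. Castellana, D. Heard, N. Naumann and L. Pol, \emph{Quillen stratification in equivariant homotopy theory}, Invent. Math. 239 (2025).

\bibitem[BHV]{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem[BKP]{BKP} D.~J. Benson, A. Kumjian and N.~C. Phillips, \emph{Symmetries of Kirchberg algebras}, Canad. Math. Bull. 46 (2003); arXiv:math/0302273.

\bibitem[Bl]{Bl} B. Blackadar, \emph{$K$-theory for operator algebras}, 2nd ed., Cambridge University Press, 1998.

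\bibitem[BD1]{BD1} U. Bunke and B. D\"unzinger, \emph{Products in $KK$- and $E$-theory}, arXiv:2609.04795.

\bibitem[BD2]{BD2} U. Bunke and B. D\"unzinger, \emph{$G$-categories, bootstrap classes and UCT}, arXiv:2609.28254.

\bibitem[CEO]{CEO} J. Chabert, S. Echterhoff and H. Oyono-Oyono, \emph{Going-down functors, the K\"unneth formula, and the Baum--Connes conjecture}, Geom. Funct. Anal. 14 (2004).

\bibitem[D1]{D1} I. Dell'Ambrogio, \emph{Tensor triangular geometry and $KK$-theory}, arXiv:1001.2637.

\bibitem[D2]{D2} I. Dell'Ambrogio, \emph{Localizing subcategories in the Bootstrap category of separable $\Cstar$-algebras}, arXiv:1003.0183.

\bibitem[DMa]{DMa} I. Dell'Ambrogio and R. Martos, \emph{Stratification in equivariant Kasparov theory}, arXiv:2412.21109.

\bibitem[DMe]{DMe} I. Dell'Ambrogio and R. Meyer, \emph{The spectrum of equivariant Kasparov theory for cyclic groups of prime order}, arXiv:2009.05424.

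\bibitem[F]{F} I. Farah, \emph{Automorphisms of the Calkin algebra preserve the Fredholm index}, arXiv:2612.19007.

\bibitem[GHT]{GHT} E. Guentner, N. Higson and J. Trout, \emph{Equivariant $E$-theory for $\Cstar$-algebras}, Mem. Amer. Math. Soc. 148 (2000).

\bibitem[HLS]{HLS} N. Higson, V. Lafforgue and G. Skandalis, \emph{Counterexamples to the Baum--Connes conjecture}, Geom. Funct. Anal. 12 (2002).

\bibitem[MN]{MN} R. Meyer and R. Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology 45 (2006).

\bibitem[Oz]{Oz} N. Ozawa, \emph{An application of expanders to $\mathbb B(\ell_2)\otimes\mathbb B(\ell_2)$}, J. Funct. Anal. 198 (2003).

\bibitem[Sch]{Sch} C. Schochet, \emph{Topological methods for $\Cstar$-algebras II: geometric resolutions and the K\"unneth formula}, Pacific J. Math. 98 (1982).

\bibitem[Sk]{Sk} G. Skandalis, \emph{Une notion de nucl\'earit\'e en $K$-th\'eorie (d'apr\`es J.~Cuntz)}, $K$-Theory 1 (1988).

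\bibitem[U]{U} O. Uuye, \emph{A note on the K\"unneth theorem for nonnuclear $\Cstar$-algebras}, arXiv:1111.7228.

\bibitem[Wa]{Wa} S. Wassermann, \emph{$\Cstar$-algebras associated with groups with Kazhdan's property T}, Ann. of Math. 134 (1991).

\bibitem[Wi]{Wi} R. Willett, \emph{Approximate ideal structures and $K$-theory}, arXiv:1908.09241.

\end{thebibliography}

\end{document}
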